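\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=cyan,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\claim}[1]{\medskip\noindent{\em #1}}

\title{Regular subgroups of $\mathsf{SL}_3(\mathbb{R})$ and surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
We prove that a torsion-free {\em regular}, or {\em divergent}, subgroup of $\SL_3(\R)$ is either free or the fundamental group of a closed surface. A question of Douba and Tsouvalas therefore has a positive answer for virtually torsion-free groups, and in particular for finitely generated ones. An infinitely generated example with unbounded torsion shows that the answer is negative in general. The same dichotomy holds for Borel-regular subgroups of $\SL_d(\R)$ whenever $d\not\equiv 0,\pm1 \bmod 8$, where it was known for Anosov subgroups.
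\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following question of Douba and Tsouvalas.

\begin{question}\label{q:DT}\textup{(}\cite[\S1]{DT}\textup{)}
Must a Zariski-dense regular subgroup of $\SL_3(\R)$ be virtually isomorphic to a Fuchsian group?
\end{question}

Here a subgroup $\Gamma$ is {\em regular} \cite{KLP}, or {\em divergent} \cite{GW}, if the ratio $\sigma_1/\sigma_2$ of the two largest singular values tends to infinity along every sequence of distinct elements of $\Gamma$. Douba and Tsouvalas proved that the regular copies of $\Z^2$ in $\SL_3(\R)$ are the lattices in minimal horospherical subgroups. Combining this with work of Oh, they showed that $\Z^2*\Z$ is not a regular subgroup of $\SL_3(\R)$. We determine all the torsion-free groups that are. By a {\em surface group} we mean the fundamental group of a closed aspherical surface, so that $\Z^2$ is included.

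\begin{theorem}\label{main}
A torsion-free regular subgroup of $\SL_3(\R)$ is a free group or a surface group.
\end{theorem}

Finite generation is not assumed. Every countable free group and every surface group occurs: one uses discrete subgroups of $\SL_2(\R)$ and $\mathsf{SO}(2,1)$, together with Euclidean crystallographic groups. Theorem \ref{main} and the description of regular $\Z^2$ subgroups in \cite{DT} give the following.

\begin{corollary}\label{cor}
Let $\Gamma<\SL_3(\R)$ be regular and virtually torsion-free. Then either $\Gamma$ is virtually isomorphic to a Fuchsian group, or a finite-index subgroup of $\Gamma$ is a lattice in a minimal horospherical subgroup.
\end{corollary}

The second alternative is incompatible with Zariski-density. By Selberg's lemma, the answer to Question \ref{q:DT} is thus positive for all finitely generated groups and for all subgroups of $\SL_3(\Z)$. The hypothesis on torsion cannot be dropped.

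\begin{proposition}\label{example}
Some Zariski-dense regular subgroup of $\SL_3(\R)$ has no finite-index subgroup isomorphic to a Fuchsian group.
\end{proposition}

Our proof of Theorem \ref{main} uses only one topological property of the flag manifold. Let $G$ be a connected linear semisimple real Lie group, and let $P$ be a proper parabolic subgroup conjugate to its opposite. We say that $G/P$ has {\em property} (BU), for Borsuk--Ulam, if there is no continuous map $F:S^2\to G/P$ such that $F(z)$ is opposite to $F(-z)$ for all $z\in S^2$. The definition of $P$-regularity is recalled in Section \ref{prelim}.

\begin{theorem}\label{local}
Suppose that $G/P$ has property \textup{(BU)} and that $\Gamma<G$ is $P$-regular. Then either $\Gamma$ is virtually a surface group, or every finitely generated subgroup of $\Gamma$ is virtually free.
\end{theorem}

\begin{theorem}\label{free}
Suppose that $G/P$ has property \textup{(BU)} and that $\Gamma<G$ is $P$-regular and torsion-free. Then $\Gamma$ is a free group or a surface group.
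\end{theorem}

\begin{proposition}\label{BU}
Property \textup{(BU)} holds in each of the following cases:
\begin{itemize}
\item[(a)] $G=\SL_d(\R)$ with $d\not\equiv0,\pm1\bmod 8$, and $P$ is the stabilizer of a full flag;
\item[(b)] $G=\SL_{2k}(\R)$ with $k$ odd, and $P$ is the stabilizer of a $k$-plane;
\item[(c)] $G=\Sp_{2n}(\R)$, and $P$ is the stabilizer of an isotropic $k$-plane with $k$ odd.
\end{itemize}
\end{proposition}

Theorem \ref{main} is the case $d=3$ of (a). For {\em Anosov} subgroups, these restrictions were known. They are due to Canary--Tsouvalas \cite{CT} for $d=3,4$, to Tsouvalas \cite{Tso} in case (b), to Dey \cite{Dey} in case (a) (with a computer verification for $d=5$), and to Dey--Greenberg--Riestenberg \cite{DGR} and Pozzetti--Tsouvalas \cite{PT} in case (c). Tsouvalas and Zhu \cite{TZ} treated relatively Anosov subgroups of $\SL_3(\R)$, and also cases (b) and (c), where their conclusion allows for free products of nilpotent groups. These works start from a hyperbolic or relatively hyperbolic group whose boundary embeds in $G/P$ with distinct points sent to opposite flags. A regular subgroup comes with no such structure, and its limit set can contain distinct flags that are not opposite.

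We work instead with pairs of distant points in a Cayley graph. Such a pair determines two opposite flags, and property (BU) says that exchanging the two points twice traces out an essential loop of flags. In a one-ended group this forces every infinite cyclic subgroup to separate the Cayley graph coarsely, and a theorem of Bowditch \cite{Bow02} then applies. For infinitely generated groups, we use property (BU) to exclude certain theta-shaped graphs from a continuum built out of Whitehead graphs.

Several of the ingredients have precedents. The exchange of two flags is related to the involution studied by Dey \cite{Dey}. Winding numbers were used to recognize surface groups by Mess and by Bowditch \cite{Bow04}, and van Kampen's obstruction was brought to discrete groups by Bestvina--Kapovich--Kleiner \cite{BKK}. The continuum of Section \ref{sec:free} is a variant of the decomposition spaces of Otal and Cashen--Macura \cite{CM}.

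For $\Sp_{2n}(\R)$ our result is optimal: if $P$ is not contained in a parabolic subgroup as in (c), then the conclusion already fails for Anosov subgroups \cite{DGR}. For $\SL_d(\R)$ it is the most that property (BU) can give. Indeed, if $P$ is not contained in a parabolic subgroup as in (a) or (b), then Evans and Riestenberg \cite{ER} construct a $2$-sphere of pairwise opposite flags in $G/P$. We do not address Kapovich's question of whether $\SL_3(\Z)$ contains a (necessarily non-regular) copy of $\Z^2*\Z$. We also leave open the following extension of a question of Sambarino (see \cite[\S7]{CT}).

\begin{question}
For $d\equiv0,\pm1\bmod 8$, is every torsion-free Borel-regular subgroup of $\SL_d(\R)$ a free group or a surface group?
\end{question}

\section{Preliminaries}\label{prelim}

Let $G$ and $P$ be as above. Let $X$ be the symmetric space of $G$, with base point $o$ and closed Weyl chamber $\overline{\mathfrak a}^+$. Let $\Theta$ be the set of simple restricted roots whose root spaces lie in the unipotent radical of $P$. Any pair $(p,q)\in X\times X$ has the form $(go,g\exp(v)o)$ with $g\in G$ and a unique $v\in\overline{\mathfrak a}^+$. We set
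$$\gap(p,q):=\min_{\alpha\in\Theta}\alpha(v).$$
This function is $G$-invariant, symmetric, and Lipschitz in each variable. A subgroup $\Gamma<G$ is {\em $P$-regular} if, for every $T$, only finitely many $\gamma\in\Gamma$ satisfy $\gap(o,\gamma o)\leq T$. Such a subgroup is discrete, hence countable. For $\SL_3(\R)$ and $P$ the stabilizer of a full flag, this is the notion of the introduction, since $(\sigma_2/\sigma_3)(g)=(\sigma_1/\sigma_2)(g^{-1})$.

A pair $(p,q)$ is {\em regular} if $\gap(p,q)>0$. In that case the flag $\varphi(p,q):=gP$ is well defined. It depends continuously and $G$-equivariantly on $(p,q)$, and is opposite to $\varphi(q,p)$; see \cite{KLP}. We thus have a map
$$\Phi(p,q):=\big(\varphi(p,q),\varphi(q,p)\big)$$
from the space of regular pairs to the space $\mathcal O$ of pairs of opposite flags. We write $\iota$ for the exchange of coordinates in either space, so that $\Phi\circ\iota=\iota\circ\Phi$. Property (BU) says precisely that no continuous map $S^2\to\mathcal O$ intertwines the antipodal map with $\iota$.

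Call a loop of regular pairs {\em trivial} if its image under $\Phi$ is null-homotopic in $\mathcal O$. Likewise, call two paths of regular pairs with the same endpoints {\em equivalent} if their images are homotopic relative to endpoints. These notions are preserved by $G$ and by $\iota$. The first projection $\mathcal O\to G/P$ is a fiber bundle with contractible fibers, so a loop is trivial as soon as its image under $\varphi$ is null-homotopic. For a point $q$ and a path $c$, we denote the path $t\mapsto(q,c(t))$ by $(q,c)$, and similarly for $(c,q)$.

\begin{lemma}\label{far}
Let $c$ be a loop in $X$. If $\gap(o,q)$ is sufficiently large, then $(c,q)$ and $(q,c)$ are trivial loops of regular pairs.
\end{lemma}

\begin{proof}
The pairs are regular because $\gap$ is Lipschitz. It suffices to show that $\varphi(c,q)$ lies in a small ball about $\varphi(o,q)$. So let $g_n,s_n\in G$ satisfy $\gap(o,g_no)\to\infty$, $s_n\to s$, and $\varphi(o,g_no)\to z$. We must show that $\varphi(s_no,g_no)\to z$.

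By the Cartan decomposition, a subsequence of $(g_n)$ converges to the constant $z$ on an open dense subset of $G/P$. Along this subsequence, $s_n^{-1}g_n$ converges to $s^{-1}z$ on the same subset. Applying the Cartan decomposition to $s_n^{-1}g_n$, we see that $s^{-1}z$ is then the only possible accumulation point of $\varphi(o,s_n^{-1}g_no)$. Hence $\varphi(s_no,g_no)=s_n\varphi(o,s_n^{-1}g_no)\to z$ along the subsequence. The same reasoning applies to any subsequence of the original sequence.
\end{proof}

We will use property (BU) through the next two lemmas. The second is modeled on the proof of the topological Radon theorem \cite{BB}.

\begin{lemma}\label{swap}
Assume \textup{(BU)}. If $\alpha$ is a path of regular pairs from $(p,q)$ to $(q,p)$, then the loop formed by $\alpha$ followed by $\iota\circ\alpha$ is not trivial.
\end{lemma}

\begin{proof}
The image of this loop under $\Phi$ is an equivariant map from the equator of $S^2$ to $\mathcal O$. A null-homotopy would extend it over one hemisphere, and equivariance would extend it over the other.
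\end{proof}

\begin{lemma}\label{tetra}
Assume \textup{(BU)}. There is no continuous map $h$ from the $1$-skeleton of a tetrahedron to $X$ such that
\begin{itemize}
\item[(i)] $(h(s),h(t))$ is regular whenever $s$ and $t$ lie on opposite closed edges;
\item[(ii)] for each vertex $v$, with opposite face $\tau$, the loop $(h(v),h|_{\partial\tau})$ is trivial.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S$ be the union of the products $\sigma\times\tau$ over all pairs of disjoint closed faces, of any dimension, of the tetrahedron. The map $(s,t)\mapsto s-t$ identifies $S$ with the boundary of a cuboctahedron, and identifies the exchange of coordinates with the antipodal map. By (i), the map $\Phi\circ(h\times h)$ is defined and equivariant on the union of the six squares of $S$. By (ii), it extends over the four triangles $\{v\}\times\tau$. It extends over the remaining four by equivariance, contradicting (BU).
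\end{proof}

Suppose that $Y$ is a Cayley graph of a finitely generated $P$-regular subgroup. The {\em orbit map} $f:Y\to X$ is the equivariant map sending each vertex $\gamma$ to $\gamma o$ and each edge to a geodesic segment. By regularity,
\begin{equation}\label{proper}
\gap\big(f(y),f(y')\big)\to\infty\quad\text{uniformly as}\quad d_Y(y,y')\to\infty.
\end{equation}
An infinite cyclic subgroup $\langle a\rangle$ has {\em codimension one} if the quotient $\langle a\rangle\backslash Y$ has more than one end.

\begin{fact}\label{bowditch}\textup{(}Bowditch \cite{Bow02}\textup{)}.
Let $\Lambda$ be a finitely generated one-ended group containing an element of infinite order. If every infinite cyclic subgroup of $\Lambda$ has a finite-index subgroup of codimension one, then $\Lambda$ is virtually a surface group.
\end{fact}

\section{Proof of Theorem \ref{local}}

Suppose that some finitely generated subgroup of $\Gamma$ is not virtually free. By Selberg's lemma, Grushko's theorem, and Stallings' theorem \cite{Sta68}, that subgroup contains a finitely generated torsion-free one-ended group $\Lambda$. We show that $\Lambda$ is virtually a surface group and has finite index in $\Gamma$.

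Let $Y$ be a Cayley graph of $\Lambda$, with metric $d$ and orbit map $f$. By (\ref{proper}), there is an integer $R\geq1$ such that $f\times f$ sends $\{(x,y)\in Y\times Y: d(x,y)\geq R\}$ to regular pairs. We speak of trivial loops and equivalent paths in this set by composing with $f\times f$. Since $Y$ is one-ended and vertex-transitive, for every $r$ there is some $r^*>r$ with the following property: two vertices at distance at least $r^*$ from a vertex $x$ can be joined by an edge path staying at distance at least $r$ from $x$.

Consider the following condition.
\begin{itemize}
\item[(U)] There is some $R_1\geq R$ such that $(1,c)$ is trivial for every edge loop $c$ in $Y$ with $d(1,c)\geq R_1$.
\end{itemize}

\claim{Claim 1. Condition \textup{(U)} does not hold.}

\begin{proof}[Proof of Claim 1]
Suppose that it does. By equivariance, $(x,c)$ is trivial for every vertex $x$ and every edge loop $c$ with $d(x,c)\geq R_1$. Set $R_2=(R_1+1)^*$. Let $\ell$ be a loop in $Y\times Y$ passing through pairs of vertices $(x_0,y_0),\dots,(x_n,y_n)=(x_0,y_0)$, where $d(x_i,y_i)\geq R_2$ and each step moves one coordinate along one edge. We show that $\ell$ is trivial.

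Let $b$ be the loop in $Y$ traced by the first coordinate. By Lemma \ref{far}, there is a vertex $z$ with $d(b,z)\geq R_2$ such that $(b,z)$ is trivial. Choose edge paths $c_i$ from $y_i$ to $z$ with $d(x_i,c_i)\geq R_1+1$ and $c_n=c_0$.

If $x_i=x_{i+1}$, then by (U) the $i$th step of $\ell$ is equivalent to $(x_i,c_i)$ followed by the reverse of $(x_{i+1},c_{i+1})$. Suppose instead that the first coordinate moves along an edge $e$. The square $e\times c_i$ consists of pairs at distance at least $R$. The step is therefore equivalent to the concatenation of $(x_i,c_i)$, of $(e,z)$, and of the reverse of $(x_{i+1},c_i)$. By (U), the path $(x_{i+1},c_i)$ may be replaced with $(x_{i+1},c_{i+1})$. Concatenating all the steps, we find that $\ell$ is equivalent to a conjugate of $(b,z)$, and so is trivial.

Now take vertices $x,y,w$ at pairwise distance at least $R_2^*$. Moving one coordinate at a time, and keeping it at distance at least $R_2$ from the other, we obtain a path
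$$\alpha:\ (x,y)\rightsquigarrow(x,w)\rightsquigarrow(y,w)\rightsquigarrow(y,x).$$
By the above, $\alpha$ followed by $\iota\circ\alpha$ is trivial. This contradicts Lemma \ref{swap}.
\end{proof}

\claim{Claim 2. For each $a\in\Lambda\smallsetminus\{1\}$, some nontrivial power of $a$ generates a subgroup of codimension one.}

\begin{proof}[Proof of Claim 2]
Let $A:\R\to Y$ be the concatenation of the $\langle a\rangle$-translates of an edge path from $1$ to $a$, with $A(0)=1$. This is a proper map. Let $A^\pm$ be its two halves, and let $N$ be the closed $R$-neighborhood of its image. Call a component of $Y\smallsetminus N$ {\em deep} if it is not contained in a bounded neighborhood of $A$.

The edges with an endpoint in $N$ fall into finitely many $\langle a\rangle$-orbits, and hence so do the components of $Y\smallsetminus N$. As $Y$ is one-ended, a deep component meets infinitely many of these edges. It is therefore preserved by a nontrivial power of $a$. If there are two deep components, then some $a^k\neq1$ preserves both. Their images are distinct unbounded components of the complement of a compact set in $\langle a^k\rangle\backslash Y$, and the claim follows.

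Suppose then that at most one component is deep. We will deduce (U), contradicting Claim 1. There is some $R'>R$ such that all vertices at distance more than $R'$ from $A$ lie in a single component $D$ of $Y\smallsetminus N$. Since $A$ is proper, there is some $R_1\geq R$ such that no vertex at distance at least $R_1$ from $1$ is within $R'+1$ of both $A^+$ and $A^-$.

Call an edge loop $c$ {\em good} if $d(A^+,c)\geq R$ or $d(A^-,c)\geq R$. In that case $(1,c)$ is trivial: slide the first coordinate far along the appropriate half of $A$ and apply Lemma \ref{far}.

Let $c$ be an edge loop with $d(1,c)\geq R_1$ that is not good. Its vertices within $R'$ of $A^+$ are neither equal nor adjacent to its vertices within $R'$ of $A^-$. We may thus cut $c$, at vertices of neither kind, into subpaths each containing vertices of at most one kind. The cutting vertices lie in $D$. Joining them to a common base vertex by edge paths in $D$ expresses $c$, up to conjugation, as a product of good loops. All paths involved stay at distance at least $R$ from $1$, so $(1,c)$ is trivial.
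\end{proof}

By Claim 2 and Fact \ref{bowditch}, the group $\Lambda$ is virtually a surface group. The following completes the proof of Theorem \ref{local}.

\claim{Claim 3. The subgroup $\Lambda$ has finite index in $\Gamma$.}

\begin{proof}[Proof of Claim 3]
Since $\Lambda$ is finitely presented, $\pi_1(Y)$ is normally generated by the $\Lambda$-translates of finitely many loops $r_1,\dots,r_m$. By regularity of $\Gamma$ and Lemma \ref{far}, there is a finite set $E\subset\Gamma$ with the following property. For each $\delta\in\Gamma\smallsetminus E$, the pair $(\delta o,f(y))$ is regular for all $y$ within distance $1$ of the identity, and each loop $(\delta o,f\circ r_j)$ is trivial.

If the index is infinite, we may pick $\gamma\in\Gamma\smallsetminus\Lambda E$. Then $\lambda^{-1}\gamma\notin E$ for all $\lambda\in\Lambda$. By equivariance, $(\gamma o,f(y))$ is regular for every $y\in Y$, and $(\gamma o,f\circ c)$ is trivial for every loop $c$ in $Y$. When $d(1,c)$ is large enough, the pair $(p,f(y))$ is regular for all $p\in[o,\gamma o]$ and all $y$ on $c$. Hence $(o,f\circ c)$ is also trivial. This is (U), which contradicts Claim 1.
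\end{proof}

\section{Proof of Theorem \ref{free}}\label{sec:free}

A torsion-free group that is virtually a surface group is a surface group \cite{Eck}, and a finitely generated torsion-free virtually free group is free \cite{Sta68}. By Theorem \ref{local}, we may thus assume that every finitely generated subgroup of $\Gamma$ is free. We may also assume that $\Gamma$ is nonabelian. Indeed, a discrete abelian linear group is finitely generated, since its Zariski closure is an abelian Lie group with finitely many components. The theorem now reduces to the following.

\begin{proposition}\label{factor}
Every nonabelian finitely generated subgroup $J<\Gamma$ is contained in a finitely generated subgroup $M<\Gamma$ that is a free factor of every finitely generated subgroup of $\Gamma$ containing $M$.
\end{proposition}

Granting this, the countable group $\Gamma$ is the union of a chain of finitely generated free groups, each a free factor of the next. Extending bases along the chain shows that $\Gamma$ is free; compare \cite{Hig}. The rest of the section proves Proposition \ref{factor}.

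Choose $x\in J$ lying in no proper free factor of $J$, for instance the product of the squares of the elements of a basis. Call a finitely generated subgroup $H<\Gamma$ {\em filled} if $x\in H$ and $x$ lies in no proper free factor of $H$. For any finitely generated $H$ containing $x$, a free factor $H^\circ$ of $H$ of least rank containing $x$ is filled. Moreover, $H^\circ$ contains every filled subgroup $H'$ of $H$, because $H'\cap H^\circ$ is a free factor of $H'$ by Kurosh's theorem. It follows that the filled subgroups form a directed set, and that a greatest filled subgroup would serve as $M$. We assume from now on that there is no greatest one, and seek a contradiction.

Let $\Gamma_x$ be the union of the filled subgroups. Only finitely many $\gamma\in\Gamma_x$ are such that $[o,xo]\times\gamma[o,xo]$ contains a non-regular pair. Fix a filled subgroup $K$ containing these elements and $J$. By Schreier's formula, the rank drops when one passes from a nonabelian finitely generated free group to a free group properly containing it with finite index. There is therefore a chain of filled subgroups
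$$K=H_0<H_1<H_2<\cdots,$$
each of infinite index in the next.

Let $H$ be a filled subgroup containing $K$, with Gromov boundary $\partial H$; we refer to points of $\partial H$ as {\em ends}. Let $L(H)$ be the graph with vertex set $H$ and an edge from $\gamma$ to $\gamma x$ for each $\gamma\in H$. Its components, which we call {\em lines}, correspond to the cosets $\gamma\langle x\rangle$. Set
$$B(H):=L(H)\cup\partial H,$$
topologized as a subset of the end compactification of a Cayley graph of $H$ containing $L(H)$. This space is compact and metrizable. Each line is an open subset accumulating at two ends. If $H<H'$, then $B(H)$ is a closed subspace of $B(H')$, since $H$ is quasiconvex in $H'$.

The translates $\gamma B(K)$, for $\gamma\in H$, are the {\em pieces} of $B(H)$. Each line lies in exactly one piece, although distinct pieces may share ends. Let $f:L(H)\to X$ be the restriction of the orbit map. Say that $Z,Z'\subset B(H)$ are {\em apart} if they are disjoint and $(f(p),f(q))$ is regular for all $p\in Z\cap L(H)$ and $q\in Z'\cap L(H)$. By the choice of $K$, we have the following.
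\begin{itemize}
\item[($*$)] Disjoint sets $Z$ and $Z'$ are apart unless some piece contains both a line meeting $Z$ and a line meeting $Z'$.
\end{itemize}

\claim{Claim 1. The space $B(H)$ is connected and locally connected, and has no cut point.}

\begin{proof}[Proof of Claim 1]
By Whitehead's lemma (see \cite{Sta99}), there is a basis of $H$ in which $x$ is cyclically reduced and has a connected Whitehead graph without cut vertices. Let $T$ be the corresponding Cayley tree. For an oriented edge $e$ of $T$, let $C_e$ be the set of ends of rays starting with $e$. The property of the basis means the following. For any vertex of $T$, consider the sets $C_e$ with $e$ issuing from that vertex, and join two of them when some line has an end in each. The resulting graph is connected, and remains so when any one of the sets is removed.

Let $B_e$ be the union of $C_e$ and all lines with both ends in $C_e$. We argue as in \cite{CM} that $B_e$ is connected. Otherwise, $C_e$ splits into two nonempty clopen parts such that no line has an end in each. By compactness, among the edges $e'$ equal to or beyond $e$, only finitely many are such that $C_{e'}$ meets both parts. Take one farthest from $e$. Each set $C_{e''}$, for $e''$ a successor of $e'$, lies in one part, and both parts occur. The previous paragraph then yields a line with an end in each part, a contradiction.

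Only finitely many lines have exactly one end in $C_e$. Adding to $B_e$ a terminal ray of each of them gives a connected neighborhood of $C_e$. Every end has a basis of neighborhoods of this form, so $B(H)$ is locally connected.

Finally, let $\eta$ be an end, and let $e_1,e_2,\dots$ be the edges of a ray to $\eta$, oriented away from $\eta$. The increasing union $\bigcup_nB_{e_n}$ is connected and contains all ends but $\eta$, and its closure contains $\eta$. Since each line accumulates at two ends, $B(H)$ is connected and remains so after removal of $\eta$, or of a point on a line ending at $\eta$.
\end{proof}

We record some standard consequences of Claim 1. Connected open subsets of $B(H)$ are path-connected. Any two points of $B(H)$ lie on a simple closed curve, by the cyclic connectivity theorem \cite{Why}. If $W$ is a component of an open subset, then $W$ is open, and the {\em accessible} points are dense in its frontier. These are the frontier points that terminate a path otherwise contained in $W$.

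\claim{Claim 2. Let $v_0,\dots,v_3\in\partial H$, and for $i<j$ let $P_{ij}$ be a path in $B(H)$ from $v_i$ to $v_j$. Then for some partition $\{0,1,2,3\}=\{i,j\}\sqcup\{k,l\}$, the paths $P_{ij}$ and $P_{kl}$ are not apart.}

\begin{proof}[Proof of Claim 2]
Suppose otherwise. Let $T$ be a Cayley tree of $H$, and let $Y=T\cup L(H)$, a Cayley graph with orbit map $f$. By (\ref{proper}), there is some $R$ such that points of $Y$ at distance at least $R$ have regular images.

Define $r_n:B(H)\to Y$ as follows. On $H\cup\partial H$, it is the projection onto the ball of radius $n$ about $1$ in $T$. It is the identity on each edge of $L(H)$ with both endpoints in that ball. It sends any other edge onto the segment of $T$ between the images of its endpoints. The map $r_n$ is continuous, being constant near each end. Furthermore, if $r_n(p_n)$ converges to an end as $n\to\infty$, then $p_n$ converges to the same end.

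We check that for large $n$ the six paths $f\circ r_n\circ P_{ij}$ satisfy the conditions of Lemma \ref{tetra}, which is the desired contradiction. If (i) fails for infinitely many $n$, there are points $p_n\in P_{ij}$ and $q_n\in P_{kl}$ on a fixed pair of opposite paths such that $(f(r_np_n),f(r_nq_n))$ is not regular. Then $d_Y(r_np_n,r_nq_n)<R$. Since the two paths are apart, $r_n$ moves $p_n$ or $q_n$, and so both images leave every compact subset of $Y$. After extraction, they converge to the same end. This end lies on both paths, which is impossible.

For (ii), let $c$ be the loop formed by the three paths not indexed by $i$. Each of them is disjoint from a path containing $v_i$, so $v_i$ is not on $c$. For large $n$, the ray in $T$ from $r_n(v_i)$ to $v_i$ stays at distance at least $R$ from $r_n\circ c$, as otherwise $c$ would accumulate at $v_i$. Sliding along this ray and applying Lemma \ref{far} shows that $(f(r_nv_i),f\circ r_n\circ c)$ is trivial.
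\end{proof}

We will mostly use the following special case.
\begin{itemize}
\item[($\theta$)] There are no ends $a,b,m_1,m_2,m_3$, with paths $\alpha_i$ from $a$ to $m_i$ and $\beta_i$ from $m_i$ to $b$ in $B(H)$, such that $\alpha_i$ and $\beta_j$ are apart whenever $i\neq j$.
\end{itemize}
To deduce it, take $v_0=a$, $v_i=m_i$, $P_{0i}=\alpha_i$, and let $P_{jk}$ be $\beta_j$ followed by the reverse of $\beta_k$.

\claim{Claim 3. Each component of the complement of a piece in $B(H)$ has at most two frontier points.}

\begin{proof}[Proof of Claim 3]
We may assume that the piece is $B(K)$. Suppose that a component $W$ of its complement has at least three frontier points. Then it has three accessible ones $v_1,v_2,v_3$. These are ends of $K$, because lines are open. The set $W$ is not contained in a line, so it contains an end $v_0$. Choose $P_{0i}$ within $W\cup\{v_i\}$. By Claim 1 for $K$, we may choose $P_{jk}$ within $B(K)\smallsetminus\{v_i\}$, where $\{i,j,k\}=\{1,2,3\}$. By ($*$), the paths $P_{0i}$ and $P_{jk}$ are apart, contradicting Claim 2.
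\end{proof}

\claim{Claim 4. Let $H'$ be a filled subgroup containing $H$ with infinite index. There is a path $\omega$ in $B(H')$ joining two distinct ends of $K$, whose interior avoids $B(H)$ and passes through an end.}

\begin{proof}[Proof of Claim 4]
As the index is infinite, there is an end $m\in\partial H'\smallsetminus\partial H$. Let $W$ be the component of $B(H')\smallsetminus B(H)$ containing $m$. By Claim 1, it has at least two frontier points, hence two accessible ones $\eta\neq\zeta$, which lie in $\partial H$. Let $\omega$ be a path from $\eta$ to $\zeta$ through $m$ with interior in $W$. If some piece $\gamma B(K)$ of $B(H)$ contains both $\eta$ and $\zeta$, then $\gamma^{-1}\omega$ is as required. We suppose that no such piece exists and derive a contradiction.

Take a simple closed curve in $B(H)$ through $\eta$ and $\zeta$, and let $C_1,C_2$ be its two arcs between these points. Each $C_i$ has an end $m_i$ in its interior. Otherwise $C_i$ would be the closure of a single line, and $\eta,\zeta$ would lie in a common piece.

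We assert that there are no points $p_1\in C_1$ and $p_2\in C_2$ lying on lines of the same piece $Q$ of $B(H)$. Suppose there are, and let $\Sigma$ be the component of $B(H')\smallsetminus Q$ containing $W$. Both $\eta$ and $\zeta$ belong to $\overline\Sigma$. One of them, say $\eta$, is not in $Q$, and so belongs to $\Sigma$. The points $p_1,p_2$ are interior to $Q$, and so are not in $\overline\Sigma$. The frontier of $\Sigma$ thus meets each of the three disjoint subarcs
$$(\eta,p_1)\subset C_1,\qquad (p_1,\zeta]\subset C_1,\qquad (\eta,p_2)\subset C_2.$$
This contradicts Claim 3 for $H'$, and proves the assertion.

Now cut $C_1$, $C_2$, $\omega$ at $m_1$, $m_2$, $m$ into paths $\alpha_i$ starting at $\eta$ and $\beta_i$ finishing at $\zeta$. For $i\neq j$, the paths $\alpha_i$ and $\beta_j$ are disjoint. The lines meeting $\omega$ lie in pieces $\gamma B(K)$ with $\gamma\notin H$. By the assertion and ($*$), the paths $\alpha_i$ and $\beta_j$ are therefore apart. This contradicts ($\theta$) for $H'$.
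\end{proof}

\noindent{\em Completing the proof of Proposition \ref{factor}.}
For each $k$, apply Claim 4 to $H_k<H_{k+1}$. We get a path $\omega_k$ between distinct ends $\eta_k,\zeta_k$ of $K$, whose interior lies in $B(H_{k+1})\smallsetminus B(H_k)$ and contains an end. By ($*$), the interiors of these paths are apart from one another and from $B(K)$.

Translating each $\omega_k$ by an element of $K$ preserves these properties. We may thus assume that the geodesic from $\eta_k$ to $\zeta_k$ in a fixed Cayley tree of $K$ passes through $1$. Along a subsequence, we then have $\eta_k\to\eta$ and $\zeta_k\to\zeta$ with $\eta\neq\zeta$. By Claim 1 and (\ref{proper}), there are path-connected neighborhoods $U$ of $\eta$ and $V$ of $\zeta$ in $B(K)$ that are apart.

Choose $k_1<k_2<k_3$ with $\eta_{k_i}\in U$ and $\zeta_{k_i}\in V$, and let $m_i$ be an end in the interior of $\omega_{k_i}$. Let $\alpha_i$ run within $U$ from $\eta$ to $\eta_{k_i}$, and then along $\omega_{k_i}$ to $m_i$. Let $\beta_i$ run along the rest of $\omega_{k_i}$, and then within $V$ to $\zeta$. Then $\alpha_i$ and $\beta_j$ are apart for $i\neq j$, contradicting ($\theta$) for $H_{k_3+1}$. This proves Proposition \ref{factor}, and with it Theorem \ref{free}. \qed

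\section{Proofs of Propositions \ref{BU} and \ref{example}}

\begin{proof}[Proof of Proposition \ref{BU}]
Suppose that $F:S^2\to G/P$ is continuous, with $F(z)$ opposite to $F(-z)$ for all $z$. We use repeatedly that real line bundles over $S^2$ are trivial.

In case (a), write $F_i(z)$ for the $i$-dimensional subspace of the flag $F(z)$. The lines $L_i(z)=F_i(z)\cap F_{d+1-i}(-z)$ satisfy
$$\R^d=L_1(z)\oplus\cdots\oplus L_d(z),\qquad L_i(-z)=L_{d+1-i}(z).$$
For $i\leq\frac{d+1}2$, choose a continuous unit vector $e_i(z)\in L_i(z)$. For $i\leq\frac d2$, the vectors $e_i(z)+e_i(-z)$ and $e_i(z)-e_i(-z)$ form a basis of $L_i(z)\oplus L_{d+1-i}(z)$. The first is an even function of $z$ and the second is odd. If $d$ is odd, then $e_{(d+1)/2}$ is itself even or odd. We obtain a continuously varying basis of $\R^d$ consisting of $k$ odd and $d-k$ even vectors, where $|d-2k|\leq1$.

The trivial bundle of rank $d$ over $\mathbb P(\R^3)$ is thus the sum of a trivial bundle and $k$ copies of the tautological line bundle. Taking total Stiefel--Whitney classes gives $(1+t)^k=1$ in $\mathbb F_2[t]/(t^3)$. Hence $4$ divides $k$, so that $d\equiv0,\pm1\bmod8$, a contradiction.

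In cases (b) and (c), let $b$ be the bilinear form on the $k$th exterior power of the standard representation given by the wedge product and by the symplectic form, respectively. It is skew-symmetric because $k$ is odd, and it is nonzero on pairs of Pl\"ucker vectors of opposite $k$-planes. Choose a nonzero Pl\"ucker vector $u(z)$ of $F(z)$ depending continuously on $z$. Then $b(u(z),u(-z))$ is a continuous odd function on $S^2$ that vanishes nowhere, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
Choose half-planes $D_1,D_2,\dots$ in $\mathbb H^2$ with pairwise disjoint closures, all missing a fixed neighborhood of some ideal point. For each $k$, choose a rotation of order $2^k$ centered so deep in $D_k$ that its nontrivial powers map the complement of $D_k$ into $D_k$. By Klein's combination theorem, these rotations generate a nonelementary Fuchsian group whose limit set is a proper subset of $\mathbb P(\R^2)$. Let $\Delta$ be its preimage in $\SL_2(\R)$, placed in the upper left block of $\SL_3(\R)$. We will adjoin a transvection to $\Delta$. The estimate below is a ping-pong argument of a standard kind; compare \cite{DK}.

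Choose $v_0\in\R^2$ and $\psi_0\in(\R^2)^*$ such that the lines $\R v_0$ and $\ker\psi_0$ are outside the limit set. For a generic such choice, we also have $\psi_0(v_0)\neq0$ and $\psi_0(\delta v_0)\neq\psi_0(v_0)$ for all $\delta\in\Delta\smallsetminus\{1\}$. Let $v\in\R^3$ and $\psi\in(\R^3)^*$ be unit multiples of $(v_0,1)$ and $(\psi_0,-\psi_0(v_0))$. Then $\psi(v)=0$, while $\psi(\delta v)\neq0$ for $\delta\neq1$.

As $\delta\to\infty$ in $\Delta$, the matrices $\delta/\|\delta\|$, normalized in operator norm, accumulate on rank-one matrices $M$ supported in the upper left block. The image and kernel in $\R^2$ of such an $M$ lie in the limit set, so $\psi(Mv)\neq0$. By compactness, there are $c,\varepsilon\in(0,1)$ such that
\begin{equation}\label{cone}
|\psi(\delta u)|\geq c\|\delta\|\,\|u\|
\end{equation}
for all $\delta\in\Delta\smallsetminus\{1\}$ and all $u$ in the cone $C=\{u:\operatorname{dist}(u,\R v)\leq\varepsilon\|u\|\}$. Fix $t\geq\max\{2/(c\varepsilon),16/c^2\}$, let $g=I+t\,v\otimes\psi$, and set $\Gamma=\langle\Delta,g\rangle$.

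\claim{Claim 1. The group $\Gamma$ is regular.}
\medskip

We have $g^n\delta u=\delta u+nt\,\psi(\delta u)v$. If $n\neq0$ and $(\delta,u)$ satisfies (\ref{cone}), then the norm of the first term is at most $\varepsilon/2$ times that of the second. Hence
$$g^n\delta u\in C\qquad\text{and}\qquad\|g^n\delta u\|\geq\tfrac c2\,|n|t\,\|\delta\|\,\|u\|.$$
Consider $w=\delta_0g^{n_1}\delta_1\cdots g^{n_k}\delta_k$, where $k\geq1$, each $n_i\neq0$, and $\delta_i\neq1$ for $0<i<k$. Apply $w$ to $v$ if $\delta_k\neq1$, and to the unit vector $u$ with $\psi(u)=1$ otherwise. Iterating the above, and using $\|\delta^{-1}\|=\|\delta\|$ for $\delta\in\Delta$, we get
$$\|w\|\geq c\prod_{i=0}^k\|\delta_i\|\prod_{i=1}^k\frac{c|n_i|t}2,\qquad\|w^{-1}\|\leq\prod_{i=0}^k\|\delta_i\|\prod_{i=1}^k2|n_i|t.$$
It follows that
$$\frac{\sigma_1(w)}{\sigma_2(w)}=\frac{\|w\|^2}{\|w^{-1}\|}\geq c^2\prod_{i=0}^k\|\delta_i\|\prod_{i=1}^k2|n_i|.$$
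Also, $(\sigma_1/\sigma_2)(\delta)=\|\delta\|$ for $\delta\in\Delta$. Since $\Delta$ is discrete, $\sigma_1/\sigma_2$ lies below any given bound on only finitely many elements of $\Gamma$.

\claim{Claim 2. The group $\Gamma$ is Zariski-dense.}
\medskip

The Lie algebra $\mathfrak h$ of its Zariski closure contains $\mathfrak{sl}_2(\R)$ and $v\otimes\psi$. As an $\mathfrak{sl}_2(\R)$-module, we have
$$\mathfrak{sl}_3(\R)=\mathfrak{sl}_2(\R)\oplus\R h\oplus\R^2\oplus(\R^2)^*,\qquad h=\operatorname{diag}(1,1,-2).$$
Since $\psi_0(v_0)\neq0$, the matrix $v\otimes\psi$ has a nonzero component in each of the last three summands. The summand $\R h$ is the only trivial one, so $h\in\mathfrak h$. The last two summands are irreducible and are distinct eigenspaces of $\operatorname{ad}h$, so they also lie in $\mathfrak h$.

\claim{Claim 3. No finite-index subgroup $\Gamma'<\Gamma$ is isomorphic to a Fuchsian group.}
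\medskip

The only involution of $\Delta$ is $s=\operatorname{diag}(-1,-1,1)$, and $\Delta$ contains a cyclic subgroup of order $2^k$ for each $k$. When $2^k>[\Gamma:\Gamma']$, this subgroup meets $\Gamma'$ nontrivially, so $s\in\Gamma'$. The centralizer of $s$ in $\Gamma'$ contains $\Gamma'\cap\Delta$, which is not virtually cyclic. In a Fuchsian group, however, the centralizer of a nontrivial element is cyclic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} E. G. Bajm\'oczy and I. B\'ar\'any, {\em On a common generalization of Borsuk's and Radon's theorem}, Acta Math. Acad. Sci. Hungar. 34 (1979), 347--350.

\bibitem{BKK} M. Bestvina, M. Kapovich, and B. Kleiner, {\em Van Kampen's embedding obstruction for discrete groups}, Invent. Math. 150 (2002), 219--235.

\bibitem{Bow02} B. H. Bowditch, {\em Splittings of finitely generated groups over two-ended subgroups}, Trans. Amer. Math. Soc. 354 (2002), 1049--1078.

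\bibitem{Bow04} B. H. Bowditch, {\em Planar groups and the Seifert conjecture}, J. Reine Angew. Math. 576 (2004), 11--62.

\bibitem{CT} R. Canary and K. Tsouvalas, {\em Topological restrictions on Anosov representations}, J. Topol. 13 (2020), 1497--1520.

\bibitem{CM} C. H. Cashen and N. Macura, {\em Line patterns in free groups}, Geom. Topol. 15 (2011), 1419--1475.

\bibitem{Dey} S. Dey, {\em On Borel Anosov subgroups of $\mathrm{SL}(d,\R)$}, arXiv:2208.02109.

\bibitem{DGR} S. Dey, Z. Greenberg, and J. M. Riestenberg, {\em Restrictions on Anosov subgroups of $\mathrm{Sp}(2n,\R)$}, arXiv:2304.13564.

\bibitem{DK} S. Dey and M. Kapovich, {\em Klein--Maskit combination theorem for Anosov subgroups: free products}, Math. Z. 305 (2023).

\bibitem{DT} S. Douba and K. Tsouvalas, {\em On regular subgroups of $\SL_3(\R)$}, arXiv:2306.11262.

\bibitem{Eck} B. Eckmann, {\em Poincar\'e duality groups of dimension two are surface groups}, in Combinatorial group theory and topology, Ann. of Math. Stud. 111, Princeton Univ. Press, 1987, 35--51.

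\bibitem{ER} P. Evans and J. M. Riestenberg, {\em Transverse spheres in flag manifolds}, arXiv:2507.19306.

\bibitem{GW} O. Guichard and A. Wienhard, {\em Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.

\bibitem{Hig} G. Higman, {\em Almost free groups}, Proc. London Math. Soc. (3) 1 (1951), 284--290.

\bibitem{KLP} M. Kapovich, B. Leeb, and J. Porti, {\em Anosov subgroups: dynamical and geometric characterizations}, Eur. J. Math. 3 (2017), 808--898.

\bibitem{PT} M. B. Pozzetti and K. Tsouvalas, {\em On projective Anosov subgroups of symplectic groups}, arXiv:2305.05018.

\bibitem{Sta68} J. R. Stallings, {\em On torsion-free groups with infinitely many ends}, Ann. of Math. (2) 88 (1968), 312--334.

\bibitem{Sta99} J. R. Stallings, {\em Whitehead graphs on handlebodies}, in Geometric group theory down under, de Gruyter, 1999, 317--330.

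\bibitem{Tso} K. Tsouvalas, {\em On Borel Anosov representations in even dimensions}, Comment. Math. Helv. 95 (2020), 749--763.

\bibitem{TZ} K. Tsouvalas and F. Zhu, {\em Topological restrictions on relatively Anosov representations}, arXiv:2401.03050.

\bibitem{Why} G. T. Whyburn, {\em On the cyclic connectivity theorem}, Bull. Amer. Math. Soc. 37 (1931), 429--433.

\end{thebibliography}

\end{document}
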